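\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\D{\mathbb{D}}\def\cD{\overline{\mathbb{D}}}\def\T{\mathbb{T}}\def\R{\mathbb{R}}
\def\EE{\mathscr{E}}\def\FF{\mathscr{F}}\def\BB{\mathscr{B}}\def\SS{\mathscr{S}}\def\GG{\mathscr{G}}
\def\MM{\mathfrak{M}}\def\bP{\mathbf{P}}\def\bQ{\mathbf{Q}}\def\bE{\mathbf{E}}
\def\e{\mathrm{e}}\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}\DeclareMathOperator{\supp}{supp}

\begin{document}

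\title{On the classification of planar diffusions\\ and related stiff problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Stiff problems on the line are solved by means of Feller's classification of one-dimensional diffusions. In this paper we establish such a classification in the plane. Every regular diffusion in a disc, symmetric or not, is turned into a martingale by a homeomorphism. Up to a time change, it is determined by this homeomorphism and by a matrix-valued measure, its Green tensor. The tensors that occur form an explicit compact convex set, and the diffusion depends continuously on its tensor. No ellipticity, smoothness or absolute continuity is assumed. Symmetric diffusions correspond to convex functions. As applications, we obtain an invariance principle for arbitrary Tutte embeddings, and we represent the limits of planar stiff problems as traces of the diffusions attached to convex functions.
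\end{abstract}

\tableofcontents

\section{Introduction}

A stiff problem asks how heat crosses a barrier whose volume vanishes while its conductivity degenerates. On the line, consider
\[
\partial_tu=\tfrac12\partial_x(k_\eps\partial_xu),\qquad k_\eps=1\ \text{ outside }(-\eps,\eps).
\]
Lejay \cite{L16} studied the case where $k_\eps=\kappa\eps$ in the barrier, and introduced the snapping out Brownian motion. Li and Sun \cite{LS18} found the general rule. The limit depends only on the total resistance $\bar\gamma=\lim\int_{-\eps}^\eps dx/k_\eps$, and the barrier is permeable, semi-permeable or impermeable according as $\bar\gamma=0$, $0<\bar\gamma<\infty$ or $\bar\gamma=\infty$.

Behind this rule stands Feller's classification \cite{F54,IM74}. A regular diffusion on an interval has a scale function, and in this scale it is a time-changed Brownian motion. The scale opens the barrier into an interval of length $\bar\gamma$, and the snapping out Brownian motion is the trace of Brownian motion on the complement of that interval \cite{LS18}. By Stone's theorem \cite{S63}, the classification is also compatible with limits.

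In higher dimensions this tool has been missing, and barriers have been treated by computations adapted to each model; see \cite{LS21} for a flat barrier in the plane. Blumenthal, Getoor and McKean \cite{BGM62} proved that the hitting distributions determine a process up to a time change. What remains is to describe the possible hitting distributions (cf.\ \cite[Chapter 8]{IM74} and \cite{Sk66}).

The purpose of this paper is to do so in dimension two. Let $X$ be a strong Markov process with continuous paths in the closed unit disc $\cD$, which ends at a point $X_\infty$ of the circle $\T$. We call $X$ \emph{regular} if the law of $X_\infty$ depends continuously and injectively on the starting point. On an interval this is precisely the usual notion of regularity. For a probability measure $\mu$ on $\D$, let $\SS(\mu)$ be the set of finite measures $\sigma$ on $\D$, with values in the positive semi-definite $2\times2$ matrices, such that
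\begin{equation}\label{EQS}
\frac12\int D^2u:d\sigma=\int u\,d\nu-\int u\,d\mu,\qquad u\in C^2(\R^2),
\end{equation}
for some probability measure $\nu$ on $\T$. Write $\SS$ for this convex set when $\mu$ is uniform on $\D$. Our results are as follows.
\begin{itemize}
\item[(1)] \emph{Scale.} If $X$ is regular, then $s(x):=\bE_xX_\infty$ is a homeomorphism of $\cD$ and $s(X)$ is a martingale (Corollary~\ref{COR24}).
\item[(2)] \emph{Classification.} Start $M=s(X)$ from the uniform law. Its \emph{Green tensor} $\sigma:=\bE\int_0^\infty\delta_{M_t}\,d\langle M\rangle_t$ belongs to $\SS$. The pair $(s,\sigma)$ determines $X$ up to a time change. Every homeomorphism fixing $\T$ pointwise and every $\sigma\in\SS$ occur together (Theorem~\ref{THM46}).
\item[(3)] \emph{Continuity.} Run at unit speed, $s(X)$ is a Feller process. These processes form a compact space, and they converge if and only if their Green tensors converge (Theorems~\ref{THM33} and \ref{THM46}).
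\item[(4)] \emph{Symmetry.} If $X$ is symmetric, its Dirichlet form is, in the coordinates $s$, the closure of $\frac12\int\nabla u\cdot\cof D^2\phi\,\nabla v$ for a convex function $\phi$. The process depends continuously on $\phi$ (Theorems~\ref{THM52} and \ref{THM54}).
\end{itemize}
On an interval the analogue of $\SS$ is a single point, which explains why no third parameter appears in Feller's theory. The disc may be replaced by any Jordan domain, since the hypotheses are topological. Regularity cannot be dropped from (1), and the Feller property and compactness in (3) fail in dimension three (Remark~\ref{RM34}).

We know of no earlier classification of this kind. Let us describe the closest results and the ideas that we borrow. For uniformly elliptic operators in the plane, Krylov \cite{K69} proved weak uniqueness, and Alessandrini and Nesi \cite{AN01} proved that harmonic coordinates are injective in the divergence form case. The latter theorem descends from those of Rad\'o, Kneser and Choquet \cite{D04} and of Tutte \cite{T63}. Our key estimate, Theorem~\ref{THM23}, is a version for arbitrary strong Markov processes of these results and of Rad\'o's gradient bound for saddle surfaces \cite[Chapter 12]{GT}. Lowther \cite{Lo08,Lo09} developed a theory of existence, uniqueness and continuity for strong Markov martingales with one space and one time variable. His use of a Lipschitz estimate as a substitute for ellipticity is a model for ours. The operator in (4) is the linearized Monge--Amp\`ere operator \cite{CG97}, and $\phi$ is the classical Airy or Maxwell--Cremona potential. Basok, Chelkak, Laslier and Russkikh \cite{BCLR} proved the convergence of harmonic functions on Tutte embeddings when the limiting potential is uniformly convex. Theorem~\ref{THM54} allows every non-affine convex limit.

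In \S\ref{SEC2} we construct the scale map, and in \S\ref{SEC3} we prove the Feller property and compactness. The classification occupies \S\ref{SEC4}. Symmetric diffusions are treated by Dirichlet forms in \S\ref{SEC5}, and we return to stiff problems in \S\ref{SEC6}.

\subsection*{Notations}
We identify $\R^2$ with $\mathbb{C}$. The open disc with centre $x$ and radius $r$ is $B(x,r)$, and $\D=B(0,1)$. We write $A:A'=\sum A_{ij}A'_{ij}$, $\nabla^\perp=(-\partial_2,\partial_1)$, and $\cof A$ for the cofactor matrix. The norm $\|u\|_{C^2}$ is the sum of the supremum norms of $u$, $\nabla u$ and $D^2u$. For a planar martingale $M$, $\langle M\rangle$ is the matrix of covariations. The exit time of a set $U$ is $\tau_U$. Laws on $C([0,\infty),\cD)$ and finite measures on $\cD$ carry the topology of weak convergence.

\section{Scale maps of planar diffusions}\label{SEC2}

\subsection{Planar diffusions}

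\begin{definition}\label{DEF21}
Let $E$ be a Borel set with $\T\subset E\subset\cD$. A \emph{diffusion} on $E$ is a Borel family $(\bP_x)_{x\in E}$ of laws on $C([0,\infty),\cD)$ with the following properties. Under $\bP_x$ the coordinate process $X$ starts at $x$, stays in $E$, and is strong Markov for the right continuous filtration. The points of $\T$ are traps, and almost surely $X_\infty:=\lim_{t\to\infty}X_t$ exists and lies in $\T$.

Let $\omega_x$ be the law of $X_\infty$ under $\bP_x$, and put $Hf(x):=\int f\,d\omega_x$. The \emph{scale map} is $s(x):=\bE_xX_\infty$. The diffusion is \emph{in natural scale} if $s(x)=x$ on $E$. It is \emph{regular} if $E=\cD$ and $x\mapsto\omega_x$ is continuous and injective.
\end{definition}

For $f\in C(\T)$, the strong Markov property shows that $Hf(X)$ is the optional projection of $f(X_\infty)$. It is therefore a right continuous martingale. In particular, $X$ is in natural scale if and only if it is a martingale.

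\begin{lemma}\label{LM22}
If $Hf(x)>c$, then a continuous path in $E$ joins $x$ to $\T$, and $Hf\ge c$ all along it.
\end{lemma}
\begin{proof}
Let $T:=\inf\{t:Hf(X_t)<c\}$. On $\{T<\infty\}$ we have $Hf(X_T)\le c$, so optional stopping gives $\bP_x(T=\infty)>0$. Almost every trajectory in this event, completed by $X_\infty$, is a path as required.
\end{proof}

\subsection{A universal Lipschitz estimate}

The next theorem holds for every diffusion. Derivatives on $\T$ are taken with respect to the angle.

\begin{theorem}\label{THM23}
For $f\in C^2(\T)$ and $x,y\in E$,
\[
|Hf(x)-Hf(y)|\le2\max\{\|f'\|_\infty,\|f''\|_\infty\}\,|s(x)-s(y)|.
\]
\end{theorem}
\begin{proof}
Suppose that the inequality fails. After exchanging $x$ and $y$ if necessary and subtracting a constant from $f$, we have $Hf(x)>0>Hf(y)$. Put
\[
v:=\frac{s(x)-s(y)}{Hf(x)-Hf(y)}\in\mathbb{C},\qquad\Psi(z):=z-vf(z),\quad z\in\T .
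\]
Then $H\Psi(x)=H\Psi(y)$. Call this point $p$.

Write $z=\e^{it}$. We have $\Psi'=i\e^{it}(1+\epsilon_1)$ and $\Psi''=-\e^{it}(1+\epsilon_2)$ with $|\epsilon_1|,|\epsilon_2|<1/2$. Hence the argument of $\Psi'$ has derivative $\operatorname{Re}\frac{1+\epsilon_2}{1+\epsilon_1}>0$, and it increases by $2\pi$ over a period. So $\Psi$ parametrizes a strictly convex Jordan curve. If $p$ were on this curve, $\omega_x$ and $\omega_y$ would be the same Dirac mass, which is not the case. Thus $p$ is inside it, and
\[
\Psi(\e^{it})-p=R(t)\e^{i\alpha(t)},\qquad R>0,\quad\alpha'>0,\quad\alpha(t+2\pi)=\alpha(t)+2\pi .
\]
Let $\beta:=\alpha^{-1}$ and $z_\theta:=\e^{i\beta(\theta)}$. For $\eta>0$ and $\theta\in\R$ set
\[
f_\theta:=\operatorname{Re}\big(\e^{-i\theta}(\Psi-p)\big)+\eta f=R\cos(\alpha-\theta)+\eta f .
\]
Fix $\eta$ so small that, for every $\theta$, the sets $\{f_\theta>0\}$ and $\{f_\theta<0\}$ are arcs containing $z_\theta$ and $z_{\theta+\pi}$ respectively. This is possible because $f_\theta/R$ is a $C^1$-small perturbation of a cosine. Note that $Hf_\theta(x)=\eta Hf(x)>0$ and $Hf_\theta(y)=\eta Hf(y)<0$.

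Call a pair of paths $\gamma,\gamma':[0,1]\to E$ \emph{$\theta$-admissible} if $\gamma$ joins $x$ to $z_\theta$, $\gamma'$ joins $y$ to $z_{\theta+\pi}$, and
\[
\inf_\gamma Hf_\theta>0>\sup_{\gamma'}Hf_\theta .
\]
Such pairs exist: apply Lemma~\ref{LM22} to $\pm f_\theta$ and continue along the two arcs. The two paths are disjoint, so $(t,t')\mapsto\gamma(t)-\gamma'(t')$ has a continuous argument on $[0,1]^2$. Normalize it at $(0,0)$ by a fixed argument of $x-y$, and let $W$ be its value at $(1,1)$.

The number $W$ depends only on $\theta$. To see this, compute it by increasing first $t'$ and then $t$. The path $\gamma$ enters only through the variation of $\arg(\gamma(t)-z_{\theta+\pi})$. This variation depends only on the endpoints of $\gamma$, because $\arg(z-z_{\theta+\pi})$ has a continuous branch on $\cD\setminus\{z_{\theta+\pi}\}$. Computing in the other order shows that $W$ does not depend on $\gamma'$ either. In particular $W(\theta+2\pi)=W(\theta)$.

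On the other hand, $\theta\mapsto Hf_\theta$ is continuous in the supremum norm. So a $\theta_0$-admissible pair, prolonged by two short arcs of $\T$, is $\theta$-admissible for $\theta$ near $\theta_0$. It follows that $W$ is a continuous argument of
\[
z_\theta-z_{\theta+\pi}=-2i\,\sin\frac{\beta(\theta+\pi)-\beta(\theta)}2\;\e^{i(\beta(\theta)+\beta(\theta+\pi))/2}.
\]
The sine is positive. Hence $W(\theta+2\pi)=W(\theta)+2\pi$, a contradiction.
\end{proof}

\begin{corollary}\label{COR24}
For every diffusion, $s(x)=s(y)$ implies $\omega_x=\omega_y$. A diffusion on $\cD$ is regular if and only if $s$ is a homeomorphism of $\cD$. In that case $s(X)$ is a diffusion in natural scale.
\end{corollary}
\begin{proof}
The first assertion follows from Theorem~\ref{THM23}. If $X$ is regular, $s$ is therefore continuous and injective. It is the identity on $\T$, so it is onto by the no-retraction theorem. Conversely, if $s$ is a homeomorphism, then $\omega$ is injective, and it is continuous by Theorem~\ref{THM23}. Finally, $s(X)$ is a martingale.
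\end{proof}

Now let $X$ be in natural scale, let $B$ be a disc with $\overline B\subset\D$, and let $u\in C^2_b(\R^2)$. Put $H_Bu(x):=\bE_xu(X_{\tau_B})$ on $E\cap B$ and $H_Bu:=u$ outside $B$. After a dilation, the process stopped at $\tau_B$ is a diffusion in natural scale on $(E\cap B)\cup\partial B$. Theorem~\ref{THM23} then gives
\begin{equation}\label{EQLIP}
|H_Bu(x)-H_Bu(y)|\le2\|u\|_{C^2}|x-y|,\qquad x,y\in E\cup B^c .
\end{equation}

\section{Canonical diffusions}\label{SEC3}

\subsection{Martingales of unit speed}

Denote the coordinate process by $Y$ and its hitting time of $\T$ by $\zeta$. Let $\MM$ be the set of laws on $C([0,\infty),\cD)$ under which $Y_t$ and $|Y_t|^2-t\wedge\zeta$ are martingales. Under such a law $\tr\langle Y\rangle_t=t\wedge\zeta$. For stopping times $S,T$ we thus have
\begin{equation}\label{EQISO}
\bE|Y_S-Y_T|^2=\bE|S\wedge\zeta-T\wedge\zeta|,\qquad\bE\sup_{u\le t}|Y_{T+u}-Y_T|^4\le Ct^2 .
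\end{equation}
If $Y_T\in B(c,r)\subset\D$ and $\tau$ is the next exit time of this disc, then
\begin{equation}\label{EQEXIT}
\bE[\tau-T\,|\,\mathcal F_T]=r^2-|Y_T-c|^2,\qquad\bE[(\tau-T)^2\,|\,\mathcal F_T]\le2r^4 .
\end{equation}
The second bound follows from the first and from $(\tau-T)^2=2\int_T^\tau(\tau-u)du$.

The \emph{Green tensor} of $\bQ\in\MM$ is the matrix-valued measure
\[
\sigma_\bQ(g):=\bE\int_0^\zeta g(Y_t)\,d\langle Y\rangle_t .
\]
Its trace is the occupation measure of $Y$ before $\zeta$. If the initial law $\mu$ is carried by $\D$, It\^o's formula gives $\sigma_\bQ\in\SS(\mu)$.

\begin{lemma}\label{LM31}
The set $\MM$ is compact, and $\bQ\mapsto\sigma_\bQ$ is continuous.
\end{lemma}
\begin{proof}
By \eqref{EQISO} and \eqref{EQEXIT}, the laws of $(Y,\zeta)$ are tight. Let $(Y,\xi)$ be a limit. Then $Y_t$ and $|Y_t|^2-t\wedge\xi$ are martingales in the filtration of $(Y_t,t\wedge\xi)$, and $|Y_\xi|=1$. Hence $\zeta\le\xi$. Optional stopping gives $\bE\zeta=\bE\xi$, so $\xi=\zeta$ and the limit belongs to $\MM$.

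For $g\in C(\cD)$ and $t>0$, consider
\[
\sum_{k\ge0}\bE\big[g(Y_{kt})(Y_{(k+1)t}-Y_{kt})^{\otimes2}\big]=\bE\int_0^\zeta g(Y_{t\lfloor u/t\rfloor})\,d\langle Y\rangle_u .
\]
Each term of the series is continuous in $\bQ$, and the series converges uniformly because $\bE\zeta^2\le2$. By \eqref{EQISO}, the right side tends to $\sigma_\bQ(g)$ as $t\downarrow0$, uniformly on $\MM$.
\end{proof}

\subsection{Walk on spheres}

We shall approximate $Y$ by Muller's walk on spheres \cite{M56}. Fix $\eps\in(0,1)$ and put $r(x):=\min\{\eps,(1-|x|)/2\}$. Define
\[
T_0:=0,\qquad Z_k:=Y_{T_k},\qquad T_{k+1}:=\inf\{t\ge T_k:|Y_t-Z_k|\ge r(Z_k)\}.
\]
The sequence $(Z_k)$ does not depend on the parametrization of the path.

\begin{lemma}\label{LM32}
For $\bQ\in\MM$ and $t=n\eps^2$, we have $\bE|Y_t-Z_n|^2\le(4+\sqrt{2t})\,\eps$.
\end{lemma}
\begin{proof}
Let $N:=\inf\{k:1-|Z_k|<2\eps\}$ and $\Delta:=T_{n\wedge N}-(n\wedge N)\eps^2$. By \eqref{EQEXIT}, $\Delta$ is a sum of martingale differences and $\bE\Delta^2\le2n\eps^4$. Note that $T_n\le\zeta$. On $\{N\ge n\}$ we have $|t\wedge\zeta-T_n|\le|\Delta|$. On $\{N<n\}$ both $t\wedge\zeta$ and $T_n$ lie in $[t\wedge T_N,\zeta]$, so $|t\wedge\zeta-T_n|\le\zeta-T_N+|\Delta|$. Finally,
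\[
\bE[\zeta-T_N;N<n]=\bE[1-|Z_N|^2;N<n]\le4\eps ,
\]
and \eqref{EQISO} gives the result.
\end{proof}

\subsection{Feller property and compactness}

Let $F$ be closed, with $\T\subset F\subset\cD$. A \emph{canonical diffusion} on $F$ is a Markov family $(\bQ_x)_{x\in F}$ with paths in $F$, such that $x\mapsto\bQ_x$ is a continuous map into $\MM$. It is a Feller process, and hence a diffusion in natural scale. Its semigroup is denoted by $P_t$. We say that canonical diffusions $Y^n$ on $F_n$ \emph{converge} to $Y$ on $F$ if $F_n\to F$ in the Hausdorff metric and $\bQ^n_{x_n}\to\bQ_x$ whenever $F_n\ni x_n\to x$.

Let $X$ be any diffusion in natural scale and $A:=\tr\langle X\rangle$. A continuous martingale is constant on the intervals where its quadratic variation is constant. So $X=Y\circ A$ for a continuous martingale $Y$ with $\zeta=A_\infty$, and the law $\bQ_x$ of $Y$ under $\bP_x$ belongs to $\MM$. We say that $Y$ is $X$ \emph{run at unit speed}.

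\begin{theorem}\label{THM33}
\begin{itemize}
\item[(1)] For a diffusion in natural scale on $E$, the family $(\bQ_x)_{x\in E}$ extends to a canonical diffusion on $\overline E$.
\item[(2)] Every sequence of canonical diffusions has a subsequence that converges to a canonical diffusion.
\end{itemize}
\end{theorem}
\begin{proof}
Under $\bP_x$, the sequence $(Z_k)$ is a Markov chain on $E$ with kernel $K_\eps u(x):=H_{B(x,r(x))}u(x)$, where $K_\eps u=u$ on $\T$. We first show that, with an absolute constant $C$,
\begin{equation}\label{EQK}
|K_\eps u(x)-K_\eps u(y)|\le C\|u\|_{C^2}|x-y|,\qquad x,y\in E .
\end{equation}
Put $d:=|x-y|$. If $r(x)\le3d$, then $r(y)\le4d$ and \eqref{EQK} is clear. Otherwise $B'':=B(x,r(x)-2d)$ contains $x$ and $y$, and it lies in both $B:=B(x,r(x))$ and $B':=B(y,r(y))$. Every point of $\partial B''$ is within $4d$ of $\partial B$ and of $\partial B'$. By \eqref{EQLIP}, $H_Bu$ and $H_{B'}u$ differ from $u$ by at most $C\|u\|_{C^2}d$ on $E\cap\partial B''$. By the strong Markov property, they differ from $H_{B''}u$ by at most the same amount on $E\cap B''$. Now \eqref{EQLIP} for $B''$ gives \eqref{EQK}.

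Extending and mollifying $u$, we deduce from \eqref{EQK} that $K_\eps u$ has a modulus of continuity depending only on the supremum norm and the modulus of $u$. The same is then true, by induction, of $x\mapsto\bE_x\prod_ju_j(Z_{n_j})$. These moduli do not depend on the diffusion. Let $\Phi=\prod_{j\le k}u_j(Y_{t_j})$ with Lipschitz functions $u_j$. By Lemma~\ref{LM32} and \eqref{EQISO}, the functions $x\mapsto\bQ_x\Phi$, taken over all diffusions in natural scale, are uniformly equicontinuous. Countably many such $\Phi$ separate the points of the compact set $\MM$. Hence, for a suitable metric on $\MM$, all the maps $x\mapsto\bQ_x$ have a common modulus of continuity.

In particular $(\bQ_x)$ extends continuously to $\overline E$, with paths in $\overline E$. Put $P_tu(x):=\bQ_x[u(Y_t)]$. By Lemma~\ref{LM32}, $K_\eps^{\lfloor t/\eps^2\rfloor}u\to P_tu$ uniformly on $E$ for every $u\in C(\overline E)$. Letting $\eps\downarrow0$ in the Markov property of $(Z_k)$ gives
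\begin{equation}\label{EQMP}
\bQ_x\Phi=P_{t_1}\big(u_1P_{t_2-t_1}(u_2\cdots P_{t_k-t_{k-1}}u_k)\big)(x),\qquad t_1<\dots<t_k .
\end{equation}
This holds on $E$, and by continuity on $\overline E$. So (1) is proved.

For (2), choose a subsequence along which the graphs of $x\mapsto\bQ^n_x$ converge in the Hausdorff metric of $\cD\times\MM$. Because of the common modulus, the limit is the graph of a continuous map on $F=\lim F_n$. The limiting paths stay in $F$, and \eqref{EQMP} passes to the limit.
\end{proof}

\begin{remark}\label{RM34}
Both assertions fail in the unit ball of $\R^3$. Let a process move as a linear Brownian motion in the direction $e_1$ if $\lfloor nx_3\rfloor$ is even, and in the direction $e_2$ otherwise. It is a strong Markov martingale of unit speed, but it is not Feller. Started from the uniform law, these processes converge as $n\to\infty$ to a mixture of the two motions, which is not Markov.
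\end{remark}

\section{Classification via Green tensors}\label{SEC4}

In \S\ref{SEC41} and \S\ref{SEC42} we fix a probability measure $\mu$ on $\D$ and $\sigma\in\SS(\mu)$. We write
\[
\lambda:=\tr\sigma,\qquad\sigma=a\lambda,\qquad Lu:=\tfrac12a:D^2u .
\]
The harmonic functions of a canonical diffusion are Lipschitz by \eqref{EQLIP}, but in general no better, and $\lambda$ may be singular. Our first task is to let $L$ act on Lipschitz functions.

\subsection{Structure of Green tensors}\label{SEC41}

For Lipschitz functions on $\cD$, we write $u_k\rightharpoonup u$ if $u_k\to u$ uniformly with bounded Lipschitz constants. Part (2) of the next lemma is in the spirit of \cite{AM16}.

\begin{lemma}\label{LM41}
\begin{itemize}
\item[(1)] There are $\rho\in L^1_{\rm loc}(\D)$ and $b\in L^1(\D;\R^2)$ such that $\dv\sigma=\nabla^\perp\rho-b$ and $\dv b=2\mu$ in $\D$.
\item[(2)] Let $u$ be Lipschitz. For $\lambda$-a.e.\ $x$, the restriction of $u$ to $x+\operatorname{Ran}a(x)$ is differentiable at $x$. Denote its gradient by $\nabla_au(x)\in\operatorname{Ran}a(x)$. If $u_k\rightharpoonup u$, then $\nabla_au_k\to\nabla_au$ weakly$^*$ in $L^\infty(\lambda)$.
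\end{itemize}
\end{lemma}
\begin{proof}
Put $\kappa:=\frac1\pi\frac{x\otimes x}{|x|^2}*\mu$ and $b:=\dv\kappa=\frac1\pi\frac{x}{|x|^2}*\mu$. Then $\kappa$ is bounded and positive semi-definite, and $\dv b=2\mu$. By \eqref{EQS}, $S:=\sigma+\kappa\,dx$ satisfies $\dv\dv S=0$ in $\D$. So $\dv S=\nabla^\perp\rho$ for some distribution $\rho$. These two equations say that there is a vector distribution $V$ with
\begin{equation}\label{EQV}
DV=\begin{pmatrix}S_{22}&-S_{12}+\rho\\-S_{12}-\rho&S_{11}\end{pmatrix}.
\end{equation}
The symmetric part of $DV$ is the positive semi-definite measure $\cof S$. Hence $V$ is locally integrable and monotone. Monotone maps are locally of bounded variation \cite[\S5]{AA99}.

By Alberti's rank one theorem \cite{A93}, the singular part of $DV$ has the form $\xi\otimes n\,|D^sV|$ with unit vectors $\xi,n$. The symmetric part of $\xi\otimes n$ has determinant $-\frac14\det(\xi,n)^2$ and is positive semi-definite, so $\xi=n$. Thus $D^sV$ is symmetric, and $\rho$ has no singular part. This proves (1). Moreover, the singular part of $\lambda$ is $\lambda^s=|D^sV|$, and $a=n^\perp\otimes n^\perp$ holds $\lambda^s$-a.e.

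For the absolutely continuous part of $\lambda$, (2) follows from Rademacher's theorem. On $\{n_j\ne0\}$, the measure $\lambda^s$ is absolutely continuous with respect to $|DV_j|$, and $DV_j$ has direction $\pm n$. By the coarea formula and De Giorgi's structure theorem \cite[Theorems 3.40 and 3.59]{AFP},
\[
|DV_j|=\int_\R\mathcal H^1|_{\Sigma_c}\,dc .
\]
Here, for a.e.\ $c$, the reduced boundary $\Sigma_c$ of $\{V_j>c\}$ is covered up to a null set by countably many $C^1$ curves, and its normal is the direction of $DV_j$. On a $C^1$ curve, a Lipschitz function has a derivative in the tangent direction almost everywhere, and these derivatives converge weakly$^*$ when $u_k\rightharpoonup u$. Integration in $c$ gives (2) for $\lambda^s$.
\end{proof}

Let $u,v$ be Lipschitz, one of them with compact support in $\D$. Put $\Gamma(u,v):=\nabla_au\cdot a\nabla_av$ and
\[
\BB(u,v):=\int\Gamma(u,v)\,d\lambda+\int\rho\,(\partial_1u\,\partial_2v-\partial_2u\,\partial_1v)\,dx-\int v\,b\cdot\nabla u\,dx .
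\]
By Lemma~\ref{LM41}, $\BB$ is continuous in each variable for $\rightharpoonup$, as long as the integrands stay supported in a fixed compact subset of $\D$. Three identities hold:
\begin{align}
\BB(u,v)&=-2\int v\,Lu\,d\lambda\qquad\text{if $u$ is smooth},\label{EQB1}\\
\BB(u,v)+\BB(v,u)&=2\int\Gamma(u,v)\,d\lambda+2\int uv\,d\mu,\label{EQB2}\\
\BB(u^2,v)&=\BB(u,2uv)-2\int v\,\Gamma(u,u)\,d\lambda .\label{EQB3}
\end{align}
For smooth $v$, \eqref{EQB1} is Lemma~\ref{LM41}(1) tested against $v\nabla u$, and the general case follows by mollification. Identity \eqref{EQB2} follows from $\dv b=2\mu$, and \eqref{EQB3} from the product rule.

\subsection{Uniqueness}\label{SEC42}

For a canonical diffusion on $F$ and a measure $\mu$ carried by $F$, write $\bQ_\mu:=\int\bQ_x\,\mu(dx)$.

\begin{lemma}\label{LM42}
Suppose that $\sigma$ is the Green tensor of $\bQ_\mu$. Let $B$ be a disc with $\overline B\subset\D$, let $u\in C^2_b(\R^2)$, and let $h$ be a Lipschitz extension of $H_Bu$ from $F\cup B^c$ to the plane. Then $\BB(h,v)=0$ for every Lipschitz function $v$ vanishing outside $B$.
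\end{lemma}
\begin{proof}
Throughout the proof $t$ tends to $0$ along $2^{-n}$. Put $a_t(x):=t^{-1}\bE_x[(Y_t-x)^{\otimes2}]$. Under $\bQ_\mu$, write $d\langle Y\rangle_r=c_r\,dr$ with $c$ bounded and adapted. By the Markov property and Lebesgue's differentiation theorem,
\[
a_t(Y_r)=\bE\Big[\frac1t\int_r^{r+t}c_{r'}\,dr'\,\Big|\,\mathcal F_r\Big]\longrightarrow c_r\quad\text{a.s., for a.e. }r .
\]
Hence $a_t$ converges $\lambda$-a.e., and its limit is the density $a$ of $\sigma$.

Let $\psi\in C_c^\infty(B)$, and write $\delta g:=g(Y_t)-g(x)$. Then
\[
\frac{P_t(h\psi)-h\psi}t(x)=h(x)\frac{\bE_x\delta\psi}t+\psi(x)\frac{\bE_x\delta h}t+\frac{\bE_x[\delta h\,\delta\psi]}t .
\]
By Taylor's formula and \eqref{EQISO}, the first term is bounded and tends to $hL\psi$ wherever $a_t\to a$. Since $h(Y_{\cdot\wedge\tau_B})$ is a martingale, $|\bE_x\delta h|\le C\bQ_x(\tau_B<t)\le Ct^2$ on $\supp\psi$. So the second term tends to $0$ uniformly.

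The third term is bounded. Take $x$ such that $a_t(x)\to a(x)$ and $\nabla_ah(x)$ exists, and let $\Pi$ be the orthogonal projection on $\operatorname{Ker}a(x)$. With $\xi:=Y_t-x$ we have
\[
|\delta h-\nabla_ah(x)\cdot\xi|\le C|\Pi\xi|+o(|\xi|),\qquad\bE_x|\Pi\xi|^2=o(t),\qquad\bE_x|\xi|^4\le Ct^2 .
\]
Hence the third term tends to $\Gamma(h,\psi)(x)$.

Since $\lambda$ is the occupation measure of $\bQ_\mu$,
\[
\int\frac{P_t(h\psi)-h\psi}t\,d\lambda=-\frac1t\int_0^t\!\int P_r(h\psi)\,d\mu\,dr\longrightarrow-\int h\psi\,d\mu .
\]
Bounded convergence now gives $\int hL\psi\,d\lambda+\int\Gamma(h,\psi)\,d\lambda+\int h\psi\,d\mu=0$. By \eqref{EQB1} and \eqref{EQB2}, this says that $\BB(h,\psi)=0$. Finally, every $v$ as in the statement is a limit for $\rightharpoonup$ of functions in $C_c^\infty(B)$.
\end{proof}

\begin{theorem}\label{THM43}
Let $(\bQ_x)$ and $(\bQ'_x)$ be canonical diffusions whose state spaces carry $\mu$. Suppose that $\bQ_\mu$ and $\bQ'_\mu$ have the same Green tensor $\sigma$. Then $\bQ_x=\bQ'_x$ for every $x\in\supp\sigma$. In particular $\bQ_\mu=\bQ'_\mu$.
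\end{theorem}
\begin{proof}
Let $F_0:=\supp\sigma\cup\T$. Under $\bQ_\mu$ the path lies in $F_0$ for almost every time, hence for all times. So $\supp\mu\subset F_0$. By the Markov property, $\bQ_x$ is carried by paths in $F_0$ for $\lambda$-a.e.\ $x$, and by continuity for all $x\in F_0$. The same applies to $\bQ'$.

Take $B$ and $u$ as in Lemma~\ref{LM42}, and let $h,h'$ be the corresponding functions for the two diffusions. The difference $w:=h-h'$ is Lipschitz and vanishes outside $B$. Moreover $\BB(w,v)=0$ for every Lipschitz $v$ vanishing outside $B$. Taking $v=w$ and using \eqref{EQB2}, we find that $\Gamma(w,w)=0$ holds $\lambda$-a.e.\ and $w=0$ holds $\mu$-a.e. Let $q(x):=|x|^2$, so that $Lq=1$. Applying \eqref{EQB1}, \eqref{EQB2} and \eqref{EQB3} in turn gives
\[
-2\int w^2\,d\lambda=\BB(q,w^2)=-\BB(w^2,q)=-\BB(w,2wq)=0 .
\]
Thus $w=0$ on $F_0$. Consequently the two walks on spheres have the same kernel on $F_0$, for every $\eps$. Lemma~\ref{LM32} yields $\bQ_x=\bQ'_x$ on $F_0$.
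\end{proof}

\subsection{Existence and continuity}

The next proof uses the mollification familiar from superposition principles \cite{Tr16}. The Feller property of the limit comes from Theorem~\ref{THM33}.

\begin{theorem}\label{THM44}
Let $\mu$ be a probability measure on $\D$ and $\sigma\in\SS(\mu)$. Then there is a canonical diffusion on $\cD$ such that $\bQ_\mu$ has Green tensor $\sigma$.
\end{theorem}
\begin{proof}
Let $\sigma_\eps,\mu_\eps,\nu_\eps$ be the convolutions of the measures in \eqref{EQS} with a mollifier supported in $B(0,\eps)$. Put $R:=1+2\eps$, and solve $\frac12\Delta g=-\nu_\eps$ in $B(0,R)$ with zero boundary values. Then $g>0$ in $B(0,R)$, and
\[
\int g\,dx=\frac12\int(R^2-|x|^2)\,d\nu_\eps=O(\eps).
\]
Set $S_\eps:=\sigma_\eps+gI$. The matrix $a_\eps:=S_\eps/\tr S_\eps$ is smooth and positive definite, and it equals $I/2$ near $\partial B(0,R)$. For smooth $u$ vanishing on $\partial B(0,R)$, \eqref{EQS} gives
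\[
\frac12\int D^2u:S_\eps\,dx=-\int u\,d\mu_\eps .
\]
Apply this to the solution of $\frac12a_\eps:D^2u=-k$ with $k$ smooth. It shows that the diffusion with generator $\frac12a_\eps:D^2$, started from $\mu_\eps$ and stopped on $\partial B(0,R)$, has occupation measure $\tr S_\eps\,dx$. Its Green tensor is therefore $S_\eps\,dx$.

After Brownian rescaling by $1/R$, we obtain canonical diffusions on $\cD$ whose initial laws tend to $\mu$ and whose Green tensors tend to $\sigma$. By Theorem~\ref{THM33}, a subsequence converges to a canonical diffusion on $\cD$. By Lemma~\ref{LM31}, its Green tensor is $\sigma$.
\end{proof}

\begin{corollary}\label{COR45}
Let $Y^n$ be canonical diffusions with initial laws $\mu_n\to\mu$, where $\mu(\D)=1$. Then $\bQ^n_{\mu_n}$ converges if and only if its Green tensor converges. In that case the limit tensor $\sigma$ belongs to $\SS(\mu)$, and $\bQ^n_{x_n}\to\bQ_x$ whenever $F_n\ni x_n\to x\in\supp\sigma$. Here $(\bQ_x)$ is given by Theorem~\ref{THM44}.
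\end{corollary}
\begin{proof}
Necessity is Lemma~\ref{LM31}. Conversely, every subsequence of $(Y^n)$ has a further subsequence converging to a canonical diffusion. This limit has Green tensor $\sigma$ by Lemma~\ref{LM31}, and Theorem~\ref{THM43} identifies it on $\supp\sigma$.
\end{proof}

We can now state the classification. A \emph{reparametrization} of $Y$ is a process $Y\circ A$, where $A$ is continuous and nondecreasing, $A_0=0$ and $A_\infty=\zeta$.

\begin{theorem}\label{THM46}
\begin{itemize}
\item[(1)] Assign to a canonical diffusion on $\cD$ its Green tensor for the uniform initial law. This map is a homeomorphism onto the convex set $\SS$, which is compact. Denote its inverse by $\sigma\mapsto Y^\sigma$.
\item[(2)] Let $X$ be a regular diffusion. There is exactly one pair $(s,\sigma)$, where $s$ is a homeomorphism of $\cD$ fixing $\T$ pointwise and $\sigma\in\SS$, with the following property: for every $x$, the process $s(X)$ under $\bP_x$ is a reparametrization of $Y^\sigma$ started at $s(x)$.
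\item[(3)] Every such pair comes from a regular diffusion.
\end{itemize}
\end{theorem}
\begin{proof}
For uniform $\mu$ we have $\supp\sigma=\cD$. So the map in (1) is injective by Theorem~\ref{THM43}, and it is onto by Theorem~\ref{THM44}. It is continuous by Lemma~\ref{LM31}, and its domain is compact by Theorem~\ref{THM33}.

The existence in (2) follows from Corollary~\ref{COR24} and Theorem~\ref{THM33}(1). For uniqueness, $\bE_xX_\infty=\bE_{s(x)}Y^\sigma_\zeta=s(x)$, so $s$ is the scale map. The walks on spheres of $Y^\sigma$ are those of $s(X)$, and they determine $Y^\sigma$ by Lemma~\ref{LM32}. For (3), the diffusion $s^{-1}(Y^\sigma)$ has scale map $s$, so it is regular by Corollary~\ref{COR24}.
\end{proof}

\begin{remark}
Two regular diffusions with the same pair $(s,\sigma)$ have the same hitting distributions. By \cite{BGM62}, each is then a time change of the other by a continuous additive functional. This functional plays the role of Feller's speed measure.
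\end{remark}

\begin{remark}
The diffusion matrix $a$ alone does not determine the process. For example, take a Walsh Brownian motion on the coordinate axes, with weight $p$ on each horizontal ray and $\frac12-p$ on each vertical ray. The matrix $a$ does not depend on $p$. Theorem~\ref{THM43} says that in the plane all such ambiguity is recorded by the occupation measure.

Theorems~\ref{THM43} and \ref{THM44} also give a mimicking result. For every continuous martingale that starts in $\D$ and ends on $\T$, there is a canonical diffusion with the same initial law, exit law and Green tensor. Its law from that initial distribution is unique.
\end{remark}

\section{Symmetric diffusions via Dirichlet forms}\label{SEC5}

We use the terminology and the standard results of \cite{CF12,FOT11}. The diffusion of a Dirichlet form is always restricted to the complement of a Borel properly exceptional set. If it has a limit on $\T$ at its lifetime, we let it rest there.

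\subsection{Convex potentials}

Let $\phi$ be a non-affine convex function on $\D$. Then $\cof D^2\phi$ is a positive semi-definite Radon measure with zero divergence. Put $\lambda_\phi:=\Delta\phi$ and write $\cof D^2\phi=a_\phi\lambda_\phi$. Let $G_\phi$ be the support of $\lambda_\phi$ in $\D$, and $F_\phi:=G_\phi\cup\T$. With $L_\phi:=\frac12a_\phi:D^2$, define
\begin{equation}\label{EQE}
\EE^\phi(u,v):=\frac12\int\nabla u\cdot a_\phi\nabla v\,d\lambda_\phi=-\int v\,L_\phi u\,d\lambda_\phi,\qquad u,v\in C_c^\infty(\D).
\end{equation}

\begin{proposition}\label{PRO51}
The form \eqref{EQE} is closable on $L^2(G_\phi,\lambda_\phi)$. Its closure $(\EE^\phi,\FF^\phi)$ is a regular strongly local Dirichlet form, associated with a unique canonical diffusion $Y^\phi$ on $F_\phi$. Moreover, $\int u^2d\lambda_\phi\le\EE^\phi(u,u)$ on $\FF^\phi$.
\end{proposition}
\begin{proof}
The second expression in \eqref{EQE} shows that the form is well defined on $L^2(\lambda_\phi)$ and closable. The first shows that it is Markovian and strongly local. Regularity holds by construction. For q.e.\ starting point, the associated diffusion solves the martingale problem for $L_\phi$ on $C_c^\infty(\D)$ and is not killed inside $\D$. We have $L_\phi x_i=0$ and $L_\phi|x|^2=1$. So it is a martingale of unit speed, with mean lifetime $1-|x|^2$, which ends on $\T$. Theorem~\ref{THM33}(1) extends it to $F_\phi$, and the extension is unique by continuity. Its Green operator is symmetric and has norm at most $1$ on $L^\infty$, hence on $L^2$. This is the last assertion.
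\end{proof}

The next theorem shows that there are no other symmetric examples. Its main point is that smooth functions are automatically a core.

\begin{theorem}\label{THM52}
Let $G$ be a nonempty relatively closed subset of $\D$, and let $(\EE,\FF)$ be a regular strongly local Dirichlet form on $L^2(G,m)$, with $m$ of full support. Suppose that, for q.e.\ $x$, its diffusion $X$ tends at its lifetime to a point $X_\infty\in\T$, and that $\bE_xX_\infty=x$. Then there is a convex function $\phi$, unique up to an affine function, such that $C_c^\infty(\D)$ is a core of $(\EE,\FF)$ and $\EE=\EE^\phi$ on this core. Furthermore, $G=G_\phi$, and $X$ is the time change of $Y^\phi$ with speed measure $m$.
\end{theorem}
\begin{proof}
\emph{Step 1: the potential.} Let $p_t$ be the semigroup of $X$, $q:=1-|x|^2$ and $g:=q-p_1q=\bE_x|X_1-x|^2$. Since $X$ ends on $\T$, we have $g>0$ q.e. Also $\int_0^\infty p_tg\,dt\le1$. So the form is transient, and the extended space $(\FF_\e,\EE)$ is a Hilbert space. For $U$ open and relatively compact in $G$, let $\FF_{\e,U}$ consist of the functions of $\FF_\e$ that vanish q.e.\ outside $U$. The orthogonal projection on $\FF_{\e,U}$ is $\Pi_Uu=u-H_Uu$, where $H_Uu:=\bE_\cdot u(X_{\tau_U})$. Moreover, $\FF\cap C_c(U)$ is dense in $\FF_{\e,U}$ \cite[\S3.4]{CF12}.

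Let $e$ be the $1$-equilibrium potential of a relatively compact neighbourhood of $\overline U$. The function $v:=(2+x_i)\wedge3e$ is $1$-excessive and dominated by $3e$. So it belongs to $\FF$ \cite[Lemma 2.3.2]{FOT11}. It equals $2+x_i$ near $\overline U$, whence $H_Uv=v$. Thus $x_i\in\FF_{\rm loc}$, and $\EE(x_i,w)=0$ for $w\in\FF\cap C_c(G)$.

Let $\sigma_{ij}$ be the mutual energy measure of $x_i$ and $x_j$. By the chain rule, $C_c^\infty(\D)\subset\FF$ and $\EE(u,v)=\frac12\int\nabla u\otimes\nabla v:d\sigma$ on it. The harmonicity of the coordinates means that $\dv\sigma=0$. So \eqref{EQV} holds with $S=\sigma$ and $\rho=0$. Therefore $V=\nabla\phi$ and $\sigma=\cof D^2\phi$ with $\phi$ convex. The form determines $D^2\phi$.

\emph{Step 2: the core.} Let $\GG$ be the closure of $C_c^\infty(\D)$ in $\FF_\e$, and let $\Lambda$ be the orthogonal projection on $\GG$. By mollification and the Banach--Saks theorem, $\GG$ contains all Lipschitz functions with compact support in $\D$. By \eqref{EQLIP}, it therefore contains $H_Bu$ for $u\in C_c^\infty(\D)$ and every disc $B$ with $\overline B\subset\D$. So the projection $\Pi_{B\cap G}$ preserves $\GG$, and hence it commutes with $\Lambda$. By a partition of unity, $\FF_{\e,U}$ is the closed span of the spaces $\FF_{\e,B\cap G}$ with $B\cap G\subset U$. Thus $\Lambda$ preserves $\FF_{\e,U}$ and commutes with $\Pi_U$. In other words,
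\begin{equation}\label{EQHU}
H_U\GG\subset\GG\qquad\text{for every relatively compact open set }U\subset G .
\end{equation}

Let $w\in\FF\cap C_c(G)$ and $\delta>0$, and put $U:=\{w\notin\delta\mathbb Z\}$. The set $G\setminus U$ consists of finitely many disjoint level sets, all compact except $\{w=0\}$. So some $u\in C_c^\infty(\D)$ agrees with $w$ on $G\setminus U$. By \eqref{EQHU}, $H_Uw=H_Uu\in\GG$. We have $|H_Uw-w|\le\delta$ by the continuity of paths, and $\EE(H_Uw,H_Uw)\le\EE(w,w)$. Letting $\delta\downarrow0$ gives $w\in\GG$. Hence $\GG=\FF_\e$.

Now approximate $w$ in $\FF_\e$ and a.e.\ by functions of $C_c^\infty(\D)$. Truncate them smoothly and multiply them by a fixed cutoff equal to $1$ on $\supp w$. The resulting functions have bounded energy and converge to $w$ in $L^2(m)$. By the Banach--Saks theorem, $C_c^\infty(\D)$ is a core.

\emph{Step 3: the time change.} The measure $\lambda_\phi=\tr\sigma$ is a sum of energy measures, so it charges no polar set. By bounded approximation, $\EE(u,v)=-\int u\,L_\phi v\,d\lambda_\phi$ for bounded quasi-continuous $u\in\FF$ and $v\in C_c^\infty(\D)$. If such a $u$ vanishes $\lambda_\phi$-a.e., it is orthogonal to $\GG=\FF_\e$ and so it is zero. Thus $\lambda_\phi$ has full quasi-support \cite[Theorem 3.3.5]{CF12}, and $G=G_\phi$. A time change by a smooth Radon measure of full quasi-support preserves the extended space and special standard cores, and it can be inverted \cite[\S5.2]{CF12}. The time change of $X$ by $\lambda_\phi$ is therefore associated with $(\EE^\phi,\FF^\phi)$.
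\end{proof}

\begin{corollary}\label{COR53}
Let $X$ be a regular diffusion associated with a regular strongly local Dirichlet form $(\EE,\FF)$ on $L^2(\D,m)$, and let $s$ be its scale map. Then there is a convex function $\phi$, affine on no open set, such that $\{u\circ s:u\in C_c^\infty(\D)\}$ is a core and
\[
\EE(u\circ s,v\circ s)=\EE^\phi(u,v).
\]
Thus the triple $(s,\phi,m)$ determines the form, and $s(X)$ run at unit speed is $Y^\phi$. Every homeomorphism fixing $\T$ pointwise and every such $\phi$ occur together.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{THM52} to $s(X)$. The identification with $Y^\phi$ holds for q.e.\ starting point, hence for all by Theorem~\ref{THM33}(1). For the converse, take $s^{-1}(Y^\phi)$.
\end{proof}

\subsection{Continuity in the potential}

\begin{theorem}\label{THM54}
Let $\phi_n,\phi$ be non-affine convex functions with $\phi_n\to\phi$ pointwise on $\D$. If $F_{\phi_n}\ni x_n\to x\in F_\phi$, then $Y^{\phi_n}$ started at $x_n$ converges in law to $Y^\phi$ started at $x$.
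\end{theorem}
\begin{proof}
Write $\lambda_n,\lambda$ for $\lambda_{\phi_n},\lambda_\phi$. We have $D^2\phi_n\to D^2\phi$ vaguely. By Theorem~\ref{THM33}, we may assume that $Y^{\phi_n}$ converges to a canonical diffusion $Y$ on some $F\supset F_\phi$. For $u,v\in C_c(\D)$ we then have
\[
\int uP^n_tv\,d\lambda_n\longrightarrow\int uP_tv\,d\lambda .
\]
So $P_t$ is $\lambda$-symmetric. Taking $v\ge0$ vanishing on $G_\phi$ shows that $F_\phi$ is invariant.

Killed on $\T$, the process $Y$ is thus a $\lambda$-symmetric Feller diffusion on $G_\phi$. Its Dirichlet form $\EE$ is regular by \cite[Lemma 1.4.2]{FOT11}, and it is strongly local. By Theorem~\ref{THM52}, $C_c^\infty(\D)$ is a core. For $u$ in this core, the spectral theorem gives
\[
0\le\EE^{\phi_n}(u,u)-\frac1t\int u(u-P^n_tu)\,d\lambda_n\le\frac t2\int(L_{\phi_n}u)^2d\lambda_n\le C_ut .
\]
Letting $n\to\infty$ and then $t\downarrow0$ yields $\EE(u,u)=\EE^\phi(u,u)$. So the two forms coincide, and $Y=Y^\phi$ on $F_\phi$.
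\end{proof}

\begin{corollary}\label{COR55}
Suppose that $F_{\phi_n}\to\cD$. Then $Y^{\phi_n}$ converges to Brownian motion run at unit speed if and only if $c_n\phi_n+\ell_n\to|x|^2$ for some constants $c_n>0$ and affine functions $\ell_n$.
\end{corollary}
\begin{proof}
The process $Y^\phi$ is unchanged when $\phi$ is replaced by $c\phi+\ell$. So sufficiency follows from Theorem~\ref{THM54}.

For necessity, fix a nonzero $k\ge0$ in $C_c(\D)$, and normalize $\phi_n$ so that $\int k\,d\lambda_n=4\int k\,dx$. By symmetry, $\int P^n_1k\,d\lambda_n\le\int k\,d\lambda_n$. The functions $P_1^nk$ converge uniformly to a function that is positive on $\D$. So $(\lambda_n)$ is locally bounded. After a supporting affine function at $0$ is subtracted, $(\phi_n)$ is relatively compact. For any limit $\phi$, Theorem~\ref{THM54} shows that $Y^\phi$ is Brownian motion run at unit speed. Hence $a_\phi=I/2$. Since $\dv(a_\phi\lambda_\phi)=0$, the normalization gives $D^2\phi=2I$.
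\end{proof}

\begin{example}
Consider a finite graph drawn in the plane with straight, non-crossing edges and conductances $c_{xy}>0$. Suppose that it is a Tutte embedding over $\D$, that is, $\sum_yc_{xy}(y-x)=0$ at each vertex $x\in\D$. Let $\mathbf t_e$ be the direction of the edge $e$ and $|e|$ its length. The tensor
\[
\sum_ec_e|e|\,\mathbf t_e\otimes\mathbf t_e\,\mathcal H^1|_e
\]
has zero divergence in $\D$. It equals $\cof D^2\phi$, where $\phi$ is the piecewise affine Maxwell--Cremona potential. The process $Y^\phi$ is the Brownian motion on the edges whose successive vertices form the random walk with conductances $c_{xy}$. So Theorem~\ref{THM54} is an invariance principle for Tutte embeddings, and Corollary~\ref{COR55} is an exact criterion for a Brownian limit. No condition on degrees, angles, conductances or the shapes of faces is needed.
\end{example}

\section{Stiff problems in the plane}\label{SEC6}

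Let $\Sigma\subset\D$ be a compact set of zero area such that $\Omega:=\D\setminus\Sigma$ is connected. It may be, for instance, a fractal arc, a tree or a Cantor set. Let $k_n$ be measurable symmetric conductivity matrices on $\D$, with $k_n=I$ at distance greater than $1/n$ from $\Sigma$. Each $k_n$ is bounded and uniformly elliptic, with constants that may depend arbitrarily on $n$. Consider on $L^2(\D,dx)$ the forms
\[
\EE^n(f,f):=\frac12\int\nabla f\cdot k_n\nabla f\,dx,\qquad f\in H^1_0(\D).
\]
The scale map $s_n$ of the associated diffusion $X^n$ is the $k_n$-harmonic extension of the identity of $\T$. It is a homeomorphism by \cite{AN01}. Let $\phi_n$ be the potential given by Corollary~\ref{COR53}, normalized by $\phi_n\ge\phi_n(0)=0$.

Recall that $\EE^n\to\EE$ in the sense of Mosco \cite{Mo94} if two conditions hold. First, $\liminf\EE^n(f_n,f_n)\ge\EE(f,f)$ whenever $f_n\to f$ weakly in $L^2$. Second, every $f$ is the strong limit of a sequence with $\limsup\EE^n(f_n,f_n)\le\EE(f,f)$. Forms are taken to be $+\infty$ outside their domains.

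\begin{theorem}\label{THM61}
Along a subsequence, $\phi_n$ converges on $\D$ to a convex function $\phi$, and $s_n$ converges on $\Omega$ to a harmonic diffeomorphism $s$ onto an open subset of $G_\phi$. Along any such subsequence the following hold.
\begin{itemize}
\item[(1)] For every starting point in $\Omega$, the process $s_n(X^n)$ run at unit speed converges in law to $Y^\phi$.
\item[(2)] The forms $\EE^n$ converge in the sense of Mosco to
\[
\EE(f,f):=\inf\big\{\EE^\phi(u,u):u\in\FF^\phi,\ u\circ s=f\text{ a.e.}\big\}.
\]
\end{itemize}
\end{theorem}
\begin{proof}
Write $\lambda_n,\lambda$ for $\lambda_{\phi_n},\lambda_\phi$. The mass $\lambda_n(\D)$ is twice the total energy of the two components of $s_n$. Comparing $s_n$ with a fixed smooth map that is the identity near $\T$ and zero near $\Sigma$, we see that this mass is bounded. So $(\phi_n)$ is locally bounded and has a convergent subsequence.

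The maps $s_n$ are bounded, and harmonic away from $\Sigma$. So we may assume that they converge to a harmonic map $s$, locally uniformly on $\Omega\cup\T$ and with all derivatives on $\Omega$. By Lewy's theorem \cite{D04}, $|\bar\partial s_n|<|\partial s_n|$ where $s_n$ is harmonic. By Hurwitz's theorem and the maximum principle, either $|\bar\partial s|<|\partial s|$ on $\Omega$, or $s$ takes its values in a line. The latter is impossible, as $s$ is the identity on $\T$. So $s$ is a local diffeomorphism, and it is injective as a limit of injective maps. For $v\in C_c(s(\Omega))$ and large $n$, the supports of $v\circ s_n$ lie in a fixed compact subset of $\Omega$, and
\begin{equation}\label{EQCH}
\int vu\,d\lambda_n=\int(vu)\circ s_n\,|Ds_n|^2dx,\qquad u\in L^2(\lambda_n).
\end{equation}
Hence the restriction of $\lambda$ to $s(\Omega)$ is the image of $|Ds|^2dx$ under $s$. In particular $s(\Omega)\subset G_\phi$, and $u\circ s$ is defined a.e.\ for $u\in L^2(\lambda)$. Assertion (1) now follows from Corollary~\ref{COR53} and Theorem~\ref{THM54}.

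For $u\in C_c^\infty(\D)$ we have $u\circ s_n\to u\circ s$ in $L^2$, and the energy of $u\circ s_n$ is $\EE^{\phi_n}(u,u)\to\EE^\phi(u,u)$. A bounded $u\in\FF^\phi$ is the $\lambda$-a.e.\ limit of uniformly bounded functions of $C_c^\infty(\D)$ whose energies converge to that of $u$. A diagonal argument and truncation give the second condition of Mosco convergence.

For the first, let $f_n\to f$ weakly in $L^2$ with bounded energies, and put $u_n:=f_n\circ s_n^{-1}$. By Corollary~\ref{COR53} and Proposition~\ref{PRO51}, $u_n\in\FF^{\phi_n}$ and
\[
\int u_n^2\,d\lambda_n\le\EE^{\phi_n}(u_n,u_n)=\EE^n(f_n,f_n).
\]
Pass to a subsequence that realizes the lower limit of the energies and along which $u_n\lambda_n\to u\lambda$ vaguely, with $u\in L^2(\lambda)$. By \eqref{EQCH}, $f=u\circ s$. For $v\in C_c(\D)$ and $t>0$, the positivity of $I-P^n_t$ gives
\[
\EE^n(f_n,f_n)\ge\frac1t\int u_n(u_n-P^n_tu_n)\,d\lambda_n\ge\frac1t\int(2u_n-v)(v-P^n_tv)\,d\lambda_n .
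\]
Extend $P_tv$ continuously from $F_\phi$ to $\cD$; it vanishes on $\T$. By Theorem~\ref{THM54}, $P^n_tv-P_tv\to0$ in $L^2(\lambda_n)$, because the $\lambda_n$-mass outside any neighbourhood of $F_\phi$ tends to $0$. So the right side converges to $t^{-1}\int(2u-v)(v-P_tv)\,d\lambda$. Letting $v\to u$ in $L^2(\lambda)$ and then $t\downarrow0$, we obtain $\liminf\EE^n(f_n,f_n)\ge\EE^\phi(u,u)\ge\EE(f,f)$.
\end{proof}

The limit in (2) is the trace form of $Y^\phi$ on $s(\Omega)$, with the image of Lebesgue measure as speed measure. The situation is thus the same as on the line. The scale map opens the barrier into the set $\D\setminus s(\Omega)$, and the limiting heat flow is obtained by deleting the time that a diffusion spends there.

\begin{example}
To see how the phases of \cite{LS18} are encoded, consider a layered conductivity $\operatorname{diag}(\alpha(x_2),\beta(x_2))$. In the harmonic coordinates $y=(x_1,\int dx_2/\beta)$, its potential is
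\[
\phi(y)=\tfrac12y_1^2+\psi(y_2),\qquad\psi''=\alpha\beta .
\]
A barrier of total resistance $\bar\gamma\in(0,\infty)$ opens into a strip of width $\bar\gamma$. If its tangential conductance $\int\alpha\,dx_2$ tends to $0$, then $\psi$ becomes affine on the strip. There $Y^\phi$ moves only vertically, and its trace is the snapping out Brownian motion. If instead $\bar\gamma=0$ and the tangential conductance has a positive limit, the strip closes and $\psi$ acquires a corner, along which the process diffuses tangentially.
\end{example}

\end{document}
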